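\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmreal}{Theorem 1}
\newtheorem*{thmorder}{Theorem 4}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\wO}{\widetilde{O}}

\title{Real and Higher-Order Satisfiability\\ with Applications in Property Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

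\begin{abstract}
Blais and Seth (STOC 2024) used the container method to show that satisfiability of a dense constraint satisfaction problem with arity $q$ and alphabet size $k$ can be $\epsilon$-tested on $\wO(kq^3/\epsilon)$ random variables. We show that efficient testing requires neither a finite alphabet nor variables that are attached to single vertices.

First, we prove a container lemma for variables in $\R^d$ with semialgebraic constraints. It shows that $\wO(q^3d^3/\epsilon)$ variables suffice to test satisfiability, and that $\wO(q^3d^3/\epsilon^2)$ suffice to estimate the optimum. Both exponents of $\epsilon$ are optimal. As a consequence, every semialgebraic graph or hypergraph property has sample complexity $\widetilde{\Theta}(1/\epsilon)$. The earlier bound for graphs was a polynomial whose degree depends on the property.

Second, we prove a polynomial sampling theorem for problems whose variables are attached to sets of up to $r$ vertices. It follows that nondeterministic testing, in the sense of Lov\'asz and Vesztergombi, can be simulated by ordinary testing with polynomial overhead, for graphs and for hypergraphs. The earlier overhead was triply exponential for graphs, and a tower of height linear in $r$ for $r$-uniform hypergraphs.
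\end{abstract}

\section{Introduction}
A dense constraint satisfaction problem (CSP) can often be understood by solving it on a few random variables. Goldreich, Goldwasser and Ron~\cite{GGR98} discovered this for graph partition problems. The phenomenon was extended to satisfiability~\cite{AS03,Soh12} and to approximation of the optimum~\cite{AFKK03}; see \cite{AIM14,BCC26} for large alphabets and large arities. All of these results face the same obstacle. The solution on the sample is chosen after the sample has been seen, and there are too many candidate solutions for a union bound.

The container method~\cite{KW82,BMS15,ST15} overcomes such obstacles by covering all solutions with a few containers, each described by a short fingerprint. Blais and Seth~\cite{BS23,BS24} brought the method to property testing. Among other results, they proved that $\wO(kq^3/\epsilon)$ variables suffice to test satisfiability when constraints have arity $q$ and variables take $k$ values. Later work has treated tolerant testing~\cite{Set25} and independent sets in hypergraphs~\cite{GNS26}, and has characterized one-sided testability in terms of containers~\cite{CSY26}.

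The satisfiability theorem applies to properties that are certified by giving each vertex one of finitely many labels. Two large families of properties have certificates of other kinds. For geometric properties, such as being a unit disk graph, the labels are points of a real vector space. For properties defined by edge colorings, orientations or modifications of the graph, the labels sit on pairs of vertices, or on larger sets. Both families have been studied with regularity lemmas, and the resulting bounds are far weaker than those for finite vertex labels. Is this loss inherent? Can satisfiability be tested when the alphabet is a continuum? And can a certificate of quadratic length make a graph property much easier to test?

\subsection{Results}

\paragraph{Testing satisfiability over the reals.}
A \emph{real $(q,d,\kappa)$-CSP} has $n$ variables with values in $\R^d$ and at most one constraint on each set of $q$ variables. Each constraint is an arbitrary Boolean function of the signs of at most $\kappa$ polynomials of degree at most $\kappa$. The coefficients are arbitrary real numbers and may differ from one constraint to the next. We write $\opt(\phi)$ for the least possible number of violated constraints, divided by $\binom nq$.

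\begin{theorem}\label{thm:real}
Satisfiability of real $(q,d,\kappa)$-CSPs can be $\epsilon$-tested with one-sided error and sample complexity $\wO(q^3d^3/\epsilon)$. The optimum can be estimated to within $\epsilon$ with sample complexity $\wO(q^3d^3/\epsilon^2)$.\footnote{The notation $\wO$ hides factors that are polylogarithmic in $q,d,\kappa$ and $1/\epsilon$. Precise formulations appear in Sections~\ref{sec:real} and~\ref{sec:order}.}
\end{theorem}

Both algorithms simply solve the problem induced on a random set of variables. Both exponents of $\epsilon$ are optimal; we do not know the optimal dependence on $q$ and $d$. A finite alphabet of size $k$ is the special case $d=1$, $\kappa=qk$, so the factor $k$ in the bound of~\cite{BS24} becomes polylogarithmic.

Theorem~\ref{thm:real} does not follow by rounding to a grid. Polynomial equations may have no solutions on a grid, and even realizing a disk graph can require exponentially many bits per coordinate~\cite{MM13}. The theorem is also false if $\R$ is replaced by $\mathbb Z$, even for linear equations (see the end of Section~\ref{sec:real}). The closest work on real alphabets that we know of is the approximation scheme of Cohen-Addad et al.~\cite{CFG24} for $\ell_0$ low-rank approximation, which reads the whole input.

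Theorem~\ref{thm:real} settles the sample complexity of a large class of properties. Fix a nonempty semialgebraic set $\Omega\subseteq\R^d$ and symmetric semialgebraic sets $A_0,A_1$ with $A_0\cup A_1=\Omega^q$. Consider the $q$-uniform hypergraphs whose vertices can be mapped to $\Omega$ so that every edge lands in $A_1$ and every non-edge lands in $A_0$. We call this a \emph{semialgebraic partition property}. When $A_0$ and $A_1$ are disjoint, it is a \emph{semialgebraic property}. Examples of the latter are interval graphs, permutation graphs, disk graphs, segment graphs, and graphs of bounded boxicity. When $\Omega$ is finite and $q=2$, we obtain the semi-homogeneous partition properties considered in~\cite{BS24}.

\begin{corollary}\label{cor:semialg}
Every semialgebraic partition property can be $\epsilon$-tested with one-sided error from $\wO(1/\epsilon)$ vertices, and the distance to it can be estimated to within $\epsilon$ from $\wO(1/\epsilon^2)$ vertices. Every $\epsilon$-tester for a semialgebraic property must inspect $\Omega(1/\epsilon)$ vertices.
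\end{corollary}

Alon conjectured, and Gishboliner and Shapira~\cite{GS17} proved, that every semialgebraic graph property has sample complexity polynomial in $1/\epsilon$. The degree of their polynomial depends on the property. Corollary~\ref{cor:semialg} shows that the true exponent is always $1$.

Theorem~\ref{thm:real} also applies to a real square matrix $A$, with a variable for each row and column and the constraints $\langle x_i,y_j\rangle=A_{ij}$. For example, $\wO(d^3/\epsilon^2)$ random rows and columns determine, to within $\epsilon$, the fraction of entries that must be changed to reach rank at most $d$. The same holds for nonnegative rank.

Blais and Seth point out that a canonical tester reads a number of constraints that is exponential in $q$. This can be avoided, even over the reals.

\begin{corollary}\label{cor:queries}
Satisfiability of real $(q,d,\kappa)$-CSPs can be $\epsilon$-tested non-adaptively, with one-sided error, by reading $\wO(q^4d^4/\epsilon^2)$ constraints.
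\end{corollary}

\paragraph{Higher-order constraints and nondeterministic testing.}
A \emph{CSP of order $r$} on a vertex set $V$ has a variable for each set of at most $r$ vertices. Each set $Q$ of $q$ vertices has a cost in $[0,1]$ that depends on the variables of the subsets of $Q$. A sample now consists of vertices, together with all the variables and costs that they span.

\begin{theorem}\label{thm:order}
For every fixed $r$, the optimum of a CSP of order $r$, arity $q$ and alphabet size $k$ can be estimated to within $\epsilon$ from $\mathrm{poly}(q,\log k,1/\epsilon)$ random vertices.
\end{theorem}

The polynomial dependence on $q$ is what makes this theorem useful, because it allows an entire tester to serve as a single constraint.

Lov\'asz and Vesztergombi~\cite{LV13} introduced \emph{nondeterministic} testers. Such a tester receives the input together with an untrusted coloring of the tuples of at most $r$ vertices, and it inspects both on $q$ random vertices. They proved that every nondeterministically testable graph property is testable, by an argument that gives no bound. Gishboliner and Shapira~\cite{GS14} obtained a tower-type bound. Karpinski and Mark\'o improved it to a triply exponential one~\cite{KM14}, and for $r$-uniform hypergraphs they obtained a tower of height linear in $r$~\cite{KM15}. These are the best previous bounds that we know of. We show that the overhead is polynomial.

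\begin{theorem}\label{thm:nondet}
Fix $r$. If a graph or hypergraph property has a nondeterministic $\epsilon$-tester with sample size $q$ whose certificates have order $r$ and $k$ colors, then it has a canonical $\epsilon$-tester with sample complexity $\mathrm{poly}(q,\log k)$. One-sided error is preserved.
\end{theorem}

So the properties that are testable with $\mathrm{poly}(1/\epsilon)$ samples, which are surveyed in~\cite{GS25}, are closed under existential quantification over relations of bounded arity. For instance, if $\Pi_1$ and $\Pi_2$ belong to this class, then so does the property of being the edge union of a graph in $\Pi_1$ and a graph in $\Pi_2$. Closure under vertex partitions, for suitable hereditary properties, was shown in~\cite{CSY26}.

Taking the certificate to be a nearby hypergraph gives the following.

\begin{corollary}\label{cor:estimate}
Fix $r$. If a property of $r$-uniform hypergraphs has an $\epsilon$-tester with sample complexity $q$, then the distance to it can be estimated to within $3\epsilon$ from $\mathrm{poly}(q,1/\epsilon)$ vertices.
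\end{corollary}

That testing implies distance estimation is due to Fischer and Newman~\cite{FN07} for graphs and to Joos, K\"uhn, Kim and Osthus~\cite{JKKO17} for hypergraphs. After the doubly exponential bound of~\cite{GKS24}, Carenini and Seth~\cite{CS26} recently obtained polynomial loss in the dense graph model. We include the corollary to show that their conclusion, in every uniformity, is a special case of Theorem~\ref{thm:order}.

\subsection{Techniques: Containers for Best Responses}

The container procedure of~\cite{BS24} makes progress by discarding pairs of a variable and a value, and it relies on there being only $kn$ such pairs. This measure of progress is not available over the reals. We work instead with \emph{best responses}. Given values for some of the variables, let $b(u)$ be the least fraction of conflicts with them that the variable $u$ can achieve by choosing its own value well. The following lemma says that there are essentially few such functions.

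\begin{lemma}[Informal]\label{lem:informal}
Consider a real CSP on $M$ variables, with $q,d,\kappa$ fixed. For every $t\le 2M$ there is a family of $M^{O(t)}$ functions on the variables with the following property: for every best-response function $b$, some member of the family is within $O(\sqrt{\log M/t})$ of $\sqrt b$ at every variable.
\end{lemma}

Each member of the family is determined by a fingerprint of $t$ labeled tuples, and its sublevel sets play the role of containers. As in~\cite{BS23,BS24}, a longer fingerprint gives a stronger guarantee, and all lengths have to be used together to obtain the optimal dependence on $\epsilon$.

\paragraph{From containers to real solutions.}
We combine the different lengths by chaining~\cite{Dud67}. This shows that a random half of the variables has nearly the correct average of $b$, simultaneously for all best-response functions. We then turn a solution on that half into a solution on all the variables. In many small steps, we remove a little of the old solution and add a little of the current best response. This is a Frank--Wolfe iteration~\cite{FW56}, and it is a continuous version of the hybrid arguments in~\cite{GGR98,MS08}. It never compares the real values of two different solutions, so it needs no discretization. Real algebraic geometry enters only when we count containers, in the spirit of~\cite{GJ95}.

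\paragraph{Fingerprints that lower the order.}
For Theorem~\ref{thm:order} we apply the same replacement process to the variables on $r$-sets. The best response at an $r$-set $e$ can be estimated from the constraints on $e$ and a few reference vertices. Every other variable in those constraints meets $e$ in a proper subset, so its value can be stored on that subset. The fingerprint of a solution of order $r$ is therefore a solution of a CSP of order $r-1$, with labels that are only polynomially longer. After $r$ reductions a single variable remains, and a union bound completes the proof.

\section{Preliminaries}

Throughout, $q,k,\kappa\ge2$ and $0<\epsilon\le\frac12$. For a function $h$ on a finite set $U$, we write $\E_U h$ for its average. A random $s$-set is always uniformly distributed.

\paragraph{Testing hypergraph properties.}
The distance between two $q$-uniform hypergraphs on the same vertex set is the fraction of $q$-sets on which they differ. A hypergraph is \emph{$\epsilon$-far} from a property $\Pi$ if its distance to every member of $\Pi$ on the same vertex set is at least $\epsilon$. An \emph{$\epsilon$-tester} accepts members of $\Pi$ with probability at least $\frac23$, and rejects $\epsilon$-far inputs with probability at least $\frac23$. It has \emph{one-sided error} if it always accepts members. A \emph{canonical} tester inspects only the structure induced on a random $s$-set, and $s$ is its \emph{sample complexity}. Its decision may be randomized and may depend on $n$. Any tester that inspects at most $s$ vertices takes this form after the vertices are randomly relabeled. Whenever a prescribed sample size exceeds $n$, the algorithm reads the whole input.

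\paragraph{Testing satisfiability.}
In a real CSP $\phi$ on $V$, each $q$-set $Q$ has a cost $c_Q$, which is $1$ if its constraint is violated and $0$ otherwise. In a CSP of order $r\le q$ with alphabet $\Sigma$, an assignment gives a value in $\Sigma$ to every subset of $V$ of size at most $r$, including the empty set. Here $c_Q$ is an arbitrary $[0,1]$-valued function of the values of the subsets of $Q$.

In both cases the \emph{cost} of an assignment is the average of $c_Q$ over all $q$-sets, and $\opt(\phi)$ is the minimum cost. The instance is $\epsilon$-far from satisfiable if $\opt(\phi)\ge\epsilon$. The restriction $\phi[S]$ keeps the $q$-sets contained in $S$, and its cost is averaged over those sets.

\paragraph{Nondeterministic testers.}
A \emph{certificate} of order $r$ assigns one of $k$ colors to each ordered tuple of at most $r$ distinct vertices. A \emph{verifier} draws $q$ distinct random vertices and decides from the restrictions of the input and the certificate to them. It is a \emph{nondeterministic $\epsilon$-tester} for $\Pi$ if two conditions hold. Every member of $\Pi$ has a certificate that is accepted with probability at least $\frac23$ (or $1$, for one-sided error). For every $\epsilon$-far input, all certificates are accepted with probability at most $\frac13$.

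\begin{remark}
In~\cite{LV13} the certificate is an edge-colored digraph from which the input can be read off, and the verifier is a tester for a property of such digraphs. This is the case $r=2$ above, once the verifier overwrites any colors that contradict the input with default ones.
\end{remark}

\paragraph{Real algebraic geometry.}
A \emph{cell} of a finite set of real polynomials is a connected component of a set on which all their signs take prescribed values in $\{-,0,+\}$. We use two standard results, in which $C$ is an absolute constant.

\begin{lemma}[Counting cells; {\cite[Theorem 7.30]{BPR06}}]\label{lem:cells}
A set of $m\ge1$ polynomials of degree at most $D\ge1$ in $\ell\ge1$ variables has at most $(CmD)^\ell$ cells, and hence at most that many sign vectors.
\end{lemma}

\begin{lemma}[Block elimination; {\cite[Algorithm 14.1 and its analysis]{BPR06}}, see also \cite{Ren92}]\label{lem:elim}
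Let $m,D\ge2$, and let $p_1,\dots,p_m$ be polynomials of degree at most $D$ in $(y,\theta)\in\R^d\times\R^\ell$. There is a set of at most $(mD)^{Cd}$ polynomials in $\theta$, each of degree at most $(mD)^{Cd}$, such that
\[
\big\{(\operatorname{sign}p_1(y,\theta),\dots,\operatorname{sign}p_m(y,\theta)) : y\in\R^d\big\}
\]
does not change as $\theta$ ranges over any one of its cells.
\end{lemma}

It is important for us that the bounds in Lemma~\ref{lem:elim} do not depend on $\ell$.

\paragraph{Sampling inequalities.}
The next lemma is a form of the relative deviation bounds of Vapnik and Chervonenkis.

\begin{lemma}\label{lem:vc}
Let $\mathcal H$ be a class of $\{0,1\}$-valued functions that has at most $\Gamma$ restrictions to any $2t$ points, and let $\mu$ be a finitely supported distribution. There are points $p_1,\dots,p_t$ in the support of $\mu$ such that every $h\in\mathcal H$ satisfies
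\[
\left|\sqrt{\E_\mu h}-\sqrt{\tfrac1t\textstyle\sum_i h(p_i)}\right|\le 2\sqrt{(\ln \Gamma+3)/t}.
\]
\end{lemma}
\begin{proof}
Draw the points independently from $\mu$, and let $a$ and $\hat a$ be the true and empirical means of $h$. By \cite[Theorem 5.1]{BBL05}, with probability at least $1-\delta$, all $h$ satisfy $a-\hat a\le 2\sqrt{a(\ln\Gamma+\ln(4/\delta))/t}$. The same statement holds with $a$ and $\hat a$ exchanged. Take $\delta=\frac13$, and note that $(a-\hat a)/\sqrt a\ge\sqrt a-\sqrt{\hat a}$ when $a>\hat a$.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $h$ be a $[0,1]$-valued function with mean $p$ on the $q$-subsets of an $n$-set $V$. Let $W$ be its mean on the $q$-subsets of a random $s$-set $S$. Then $\E W=p$, and $\E e^{z(W-p)}\le e^{z^2q^2/(2s)}$ for all real $z$. If $s\ge2q^2$, then $\mathrm{Var}\,W\le3q^2p/s$.
\end{lemma}
\begin{proof}
The mean is $p$ by symmetry. Replacing one element of $S$ changes $W$ by at most $q/s$. So the martingale that exposes the elements of $S$ one at a time has increments at most $q/s$, and Azuma's inequality gives the exponential bound.

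For the variance, write $\E W^2=\E[h(Q)h(Q')]$, where $Q,Q'$ are independent random $q$-subsets of $S$. They intersect with probability at most $q^2/s$, and conditioned on this the expectation is at most $p$. Conditioned on being disjoint, they form a uniform disjoint pair in $V$, so the expectation is at most $p^2/(1-q^2/n)\le p^2(1+2q^2/n)$.
\end{proof}

\section{Satisfiability Testing over the Reals}\label{sec:real}

In this section we prove Theorem~\ref{thm:real}. We first define fingerprints and prove the container lemma. We then show that a solution on a random half of the variables extends to all of them at small cost. The theorem follows by repeated halving.

Fix a real $(q,d,\kappa)$-CSP $\phi$, and a set $U$ of $M\ge q$ of its variables.

\subsection{Container Procedure}

A \emph{labeled variable} is a pair $(u,y)\in U\times\R^d$. Given labeled variables $z_i=(u_i,y_i)$ for $i=1,\dots,q$, define $c(z_1,\dots,z_q)$ as follows. If the $u_i$ are distinct, it is the cost of $\{u_1,\dots,u_q\}$ when each $u_i$ takes the value $y_i$. Otherwise it is $0$. The function $c$ is symmetric in its arguments.

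A \emph{mixed assignment} is a finitely supported probability measure $\nu$ on $U\times\R^d$. With $Z_1,\dots,Z_q$ drawn independently from $\nu$, define
\[
F(\nu)=\E\, c(Z_1,\dots,Z_q),\qquad
f_\nu(u,y)=\E\, c((u,y),Z_2,\dots,Z_q),\qquad
b_\nu(u)=\min_{y\in\R^d}f_\nu(u,y).
\]
The minimum is attained because $f_\nu$ takes finitely many values. We call $b_\nu$ the \emph{best-response function} of $\nu$.

A \emph{fingerprint} of length $t$ is a sequence $P=(p_1,\dots,p_t)$, where each $p_i$ is a $(q-1)$-tuple of labeled variables. It defines
\[
f_P(u,y)=\frac1t\sum_{i=1}^t c((u,y),p_i),\qquad b_P(u)=\min_{y\in\R^d} f_P(u,y).
\]
The sublevel sets of $b_P$ are our containers. For example, suppose that an assignment satisfies $\phi[S]$ and that all entries of $P$ are taken from this assignment. Then $S\subseteq\{u:b_P(u)=0\}$.

\subsection{Container Lemma}

Let $C_1$ be a sufficiently large absolute constant, and set
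\[
L=C_1d\ln(\kappa M),\qquad K=C_1qd^2\ln(\kappa M).
\]

\begin{lemma}[Precise form of Lemma~\ref{lem:informal}]\label{lem:container}
For every integer $1\le t\le2M$ there is a family $\cG_t$ of at most $e^{Kt}$ functions $U\to[0,1]$ with the following property. For every mixed assignment $\nu$, some $g\in\cG_t$ satisfies
\[
\big|g(u)-\sqrt{b_\nu(u)}\big|\le\sqrt{L/t}\qquad\text{for all }u\in U.
\]
\end{lemma}
\begin{proof}
Let $\cG_t$ consist of the functions $\sqrt{b_P}$, where $P$ ranges over the fingerprints of length $t$.

We first find a fingerprint for $\nu$. Consider the functions $p\mapsto c((u,y),p)$ on $(q-1)$-tuples of labeled variables, indexed by $(u,y)\in U\times\R^d$. Fix $u$ and any $2t$ tuples. The values of the function on these tuples are determined by the signs of at most $2t\kappa$ polynomials in $y$, each of degree at most $\kappa$. By Lemma~\ref{lem:cells}, the class has at most $M(2Ct\kappa^2)^d$ restrictions to any $2t$ tuples. Applying Lemma~\ref{lem:vc} with $\mu=\nu^{\otimes(q-1)}$ gives a fingerprint $P$ with
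\[
\big|\sqrt{f_P(u,y)}-\sqrt{f_\nu(u,y)}\big|\le\sqrt{L/t}\qquad\text{for all }(u,y).
\]
Taking the minimum over $y$ gives the required approximation.

We now count the functions $b_P$. There are $M^{(q-1)t}$ ways to choose the variables that appear in $P$. Fix them, and collect their labels into a vector $\theta\in\R^\ell$, where $\ell=(q-1)td$. For each $u$, the value $f_P(u,y)$ is determined by the signs of at most $t\kappa$ polynomials in $(y,\theta)$. Hence $b_P(u)$ is determined by the set of sign vectors that these polynomials realize as $y$ varies. By Lemma~\ref{lem:elim}, there is a set $\mathcal Q_u$ of at most $(t\kappa^2)^{Cd}$ polynomials in $\theta$, of degree at most $(t\kappa^2)^{Cd}$, such that $b_P(u)$ is constant on each cell of $\mathcal Q_u$.

Every cell of $\bigcup_{u\in U}\mathcal Q_u$ lies in a single cell of each $\mathcal Q_u$, so the whole function $b_P$ is constant on it. By Lemma~\ref{lem:cells},
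\[
|\cG_t|\le M^{(q-1)t}\big(CM(t\kappa^2)^{2Cd}\big)^{(q-1)td}\le e^{Kt}.\qedhere
\]
\end{proof}

\subsection{Sampling Lemma}

\begin{definition}
A set $S\subseteq U$ is \emph{$\alpha$-representative} in $U$ if every mixed assignment $\nu$ satisfies
\[
\E_U b_\nu-\E_S b_\nu\le\alpha\sqrt{\E_U b_\nu}.
\]
\end{definition}

The condition covers all mixed assignments, including those that are chosen with knowledge of $S$.

\begin{lemma}\label{lem:representative}
Let $M/2\le s\le M$. With probability at least $1-\frac1{10M}$, a random $s$-subset $S$ of $U$ is $\alpha$-representative in $U$ for
\[
\alpha=14\lceil\log_2M\rceil\sqrt{LK/s}=O\Big(\sqrt{qd^3/s}\,\ln^2(\kappa M)\Big).
\]
\end{lemma}
\begin{proof}
Write $\|h\|=(\E_Uh^2)^{1/2}$. We first show that for every fixed $h\colon U\to\R$ and every $a>0$,
\begin{equation}\label{eq:tail}
\Pr\Big[\E_Uh-\E_Sh>\|h\|\sqrt{a/s}\Big]\le(M+1)e^{-a}.
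\end{equation}
Select each $u\in U$ independently with probability $s/M$, and let $\xi_u$ be the indicator that $u$ is selected. By Hoeffding's inequality,
\[
\Pr\Big[\sum_u(s/M-\xi_u)h(u)>\|h\|\sqrt{as}\Big]\le e^{-2as/M}\le e^{-a}.
\]
Exactly $s$ elements are selected with probability at least $1/(M+1)$, since $s$ is a mode of the binomial distribution. Conditioned on this event, the selected set is distributed as $S$, and the sum equals $s(\E_Uh-\E_Sh)$. This proves \eqref{eq:tail}.

Let $J=\lceil\log_2M\rceil$. For $0\le j\le J$, let $\eta_j=\sqrt{L/2^j}$ and
\[
\cG'_j=\big\{\max(g-\eta_j,0):g\in\cG_{2^j}\big\}.
\]
Since $\eta_0\ge1$, the family $\cG'_0$ contains only the zero function. For each $1\le j\le J$, apply \eqref{eq:tail} with $a=3K2^j$ to all functions $h=g^2-g'^2$ with $g\in\cG'_j$ and $g'\in\cG'_{j-1}$. There are at most $e^{2K2^j}$ of them. So, except with probability $(M+1)\sum_{j\ge1}e^{-K2^j}\le\frac1{10M}$, all these functions satisfy
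\begin{equation}\label{eq:increment}
\E_Uh-\E_Sh\le\|h\|\sqrt{3K2^j/s}.
\end{equation}
Assume that this holds.

Fix $\nu$ and let $g=\sqrt{b_\nu}$. By Lemma~\ref{lem:container}, for each $j$ there is $g_j\in\cG'_j$ with $0\le g_j\le g\le g_j+2\eta_j$. Therefore
\[
0\le g^2-g_j^2\le4\eta_jg.
\]
It follows that $h_j=g_j^2-g_{j-1}^2$ satisfies $|h_j|\le4\eta_{j-1}g$ pointwise. By \eqref{eq:increment},
\[
\E_Uh_j-\E_Sh_j\le4\eta_{j-1}\|g\|\sqrt{3K2^j/s}\le10\|g\|\sqrt{LK/s}.
\]
The remainder $g^2-g_J^2$ is nonnegative, and its average on $U$ is at most $4\eta_J\|g\|\le4\|g\|\sqrt{LK/s}$. Since $b_\nu=\sum_{j=1}^Jh_j+(g^2-g_J^2)$, we obtain
\[
\E_Ub_\nu-\E_Sb_\nu\le(10J+4)\|g\|\sqrt{LK/s}\le\alpha\sqrt{\E_Ub_\nu}.\qedhere
\]
\end{proof}

\subsection{Extension Lemma}

For a set $S$ of $s\ge q$ variables, let
\[
\val(S)=\frac{s(s-1)\cdots(s-q+1)}{s^q}\,\opt(\phi[S]).
\]
This is the minimum of $F(\lambda)$ over the uniform measures $\lambda$ on sets $\{(u,y_u):u\in S\}$.

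\begin{lemma}\label{lem:extension}
If $\alpha>0$, $|S|\ge q$ and $S$ is $\alpha$-representative in $U$, then $\sqrt{\val(U)}\le\sqrt{\val(S)}+2q\alpha$.
\end{lemma}
\begin{proof}
Let $\lambda$ be a measure that attains $\val(S)$, and fix an integer $T\ge\max(2q,4q^2/\alpha^2)$. Start from $\nu_0=\lambda$. For $\tau=0,\dots,T-1$, choose for each $u\in U$ a value $y_\tau(u)$ that attains $b_{\nu_\tau}(u)$. Let $\sigma_\tau$ be the uniform measure on $\{(u,y_\tau(u)):u\in U\}$, and set
\[
\nu_{\tau+1}=\nu_\tau+\frac1T(\sigma_\tau-\lambda).
\]
Then $\nu_\tau=(1-\frac\tau T)\lambda+\frac1T\sum_{i<\tau}\sigma_i$, so each $\nu_\tau$ is a mixed assignment.

Fix $\tau$, and abbreviate $F_\tau=F(\nu_\tau)$, $f=f_{\nu_\tau}$ and $b=b_{\nu_\tau}$. Expand $\nu_{\tau+1}^{\otimes q}$ in powers of $(\sigma_\tau-\lambda)/T$, which has total variation norm at most $2/T$. The terms of degree at least two contribute at most $\sum_{j\ge2}\binom qj(2/T)^j\le4q^2/T^2$. Also $\int f\,d\sigma_\tau=\E_Ub$ and $\int f\,d\lambda\ge\E_Sb$. Hence
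\begin{equation}\label{eq:step}
F_{\tau+1}-F_\tau\le\frac qT\big(\E_Ub-\E_Sb\big)+\frac{4q^2}{T^2}.
\end{equation}

We claim that $\E_Ub-\E_Sb\le\alpha(\sqrt{F_\tau}+\alpha)$. We may assume that $\E_Ub>\E_Sb$. Then
\[
F_\tau=\int f\,d\nu_\tau\ge\Big(1-\frac\tau T\Big)\E_Sb+\frac\tau T\E_Ub\ge\E_Sb.
\]
Dividing the representativeness inequality by $\sqrt{\E_Ub}+\sqrt{\E_Sb}$ gives
\[
\sqrt{\E_Ub}\le\sqrt{\E_Sb}+\alpha\le\sqrt{F_\tau}+\alpha.
\]
Substituting this back into the representativeness inequality proves the claim.

Let $x=\max_{0\le\tau\le T}\sqrt{F_\tau}$. Summing \eqref{eq:step} up to the maximizing index gives $x^2\le F_0+q\alpha x+(q+1)\alpha^2$. So
\[
x\le q\alpha+\sqrt{F_0+(q+1)\alpha^2}\le\sqrt{\val(S)}+2q\alpha.
\]

Finally, give each $u\in U$ the value $y_\tau(u)$ for an independent uniformly random $\tau\in\{0,\dots,T-1\}$. Distinct variables receive independent values, and $c$ vanishes on tuples with a repeated variable. So the expected value of $F$ on the resulting assignment of $U$ is exactly $F(\nu_T)$. Hence $\val(U)\le F(\nu_T)\le x^2$.
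\end{proof}

\subsection{Proof of Theorem~\ref{thm:real}}

\begin{thmreal}[Precise formulation]
There is an absolute constant $C_0$ such that the following holds. Let $\phi$ be a real $(q,d,\kappa)$-CSP on $n$ variables, and let $S$ be a random set of $s$ variables, where $q\le s\le n$. With probability at least $\frac45$,
\begin{equation}\label{eq:main}
\Big|\sqrt{\opt(\phi[S])}-\sqrt{\opt(\phi)}\Big|\le C_0\sqrt{\frac{q^3d^3}{s}}\,\ln^2(\kappa s).
\end{equation}
In particular, $O\big(\frac{q^3d^3}{\epsilon}\ln^4\frac{\kappa qd}{\epsilon}\big)$ variables suffice for one-sided $\epsilon$-testing, and $O\big(\frac{q^3d^3}{\epsilon^2}\ln^4\frac{\kappa qd}{\epsilon}\big)$ suffice to estimate $\opt(\phi)$ to within $\epsilon$.
\end{thmreal}
\begin{proof}
We may assume that $s\ge2q^2$, since otherwise \eqref{eq:main} is trivial. Write $p=\opt(\phi)$.

Let $W$ be the cost on $S$ of a fixed optimal assignment of $\phi$, so that $\opt(\phi[S])\le W$. If $p=0$, then $W=0$. Otherwise, Lemma~\ref{lem:fixed} gives
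\[
\E(\sqrt W-\sqrt p)^2\le\mathrm{Var}(W)/p\le3q^2/s.
\]
So $\sqrt{\opt(\phi[S])}\le\sqrt p+6q/\sqrt s$ with probability at least $\frac9{10}$.

For the other direction, let $s_i=\min(2^is,n)$, and let $I$ be the first index with $s_I=n$. Generate $S$ through a chain $V=U_I\supset\dots\supset U_0=S$, where $U_i$ is a random $s_i$-subset of $U_{i+1}$. By Lemma~\ref{lem:representative}, except with probability $\sum_{i<I}\frac1{10s_i}\le\frac1{10}$, every $U_i$ is $\alpha_i$-representative in $U_{i+1}$, where
\[
\alpha_i=O\Big(\sqrt{qd^3/(2^is)}\,\ln^2(2^{i+1}\kappa s)\Big).
\]
These numbers sum to $O(\sqrt{qd^3/s}\,\ln^2(\kappa s))$. Applying Lemma~\ref{lem:extension} at each step gives
\[
\sqrt{\val(V)}\le\sqrt{\val(S)}+O\Big(\sqrt{q^3d^3/s}\,\ln^2(\kappa s)\Big).
\]
Since $\val(S)\le\opt(\phi[S])$ and $p\le\val(V)+q^2/n$, this proves \eqref{eq:main}.

The tester chooses $s$ so that the right side of \eqref{eq:main} is at most $\sqrt\epsilon/2$, and it accepts when $\phi[S]$ is satisfiable. Satisfiable instances are always accepted. If $p\ge\epsilon$, then $\opt(\phi[S])\ge\epsilon/4$ with probability at least $\frac45$. The estimator makes the right side at most $\epsilon/2$ and outputs $\opt(\phi[S])$. This is correct because $|a-a'|\le2|\sqrt a-\sqrt{a'}|$ for $a,a'\in[0,1]$.
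\end{proof}

The exponent in the estimation bound is optimal for the usual reason. Consider a graph that consists of a clique and isolated vertices. Estimating its distance to the empty graph requires estimating the fraction of vertices in the clique, which takes $\Omega(1/\epsilon^2)$ samples. The lower bound for testing is part of Corollary~\ref{cor:semialg}.

\subsection{Proofs of Corollaries~\ref{cor:semialg} and~\ref{cor:queries}}

\begin{proof}[Proof of Corollary~\ref{cor:semialg}]
Let $\Pi$ be defined by $\Omega,A_0,A_1$. Given a hypergraph $G$, let $\phi_G$ require each edge to land in $A_1$ and each non-edge to land in $A_0$. This is a real CSP whose parameters depend only on $\Pi$, and $\phi_G[S]$ is determined by $G[S]$.

We claim that $\opt(\phi_G)=\dist(G,\Pi)$. A value outside $\Omega$ violates every constraint on its variable, so some optimal assignment takes all its values in $\Omega$. Since $A_0\cup A_1=\Omega^q$, flipping the $q$-sets that it violates turns $G$ into a member of $\Pi$. Conversely, an assignment that represents $G'\in\Pi$ violates only $q$-sets on which $G$ and $G'$ differ. The upper bounds now follow from Theorem~\ref{thm:real}.

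For the lower bound, suppose that $A_0\cap A_1=\emptyset$ and $\epsilon\le\frac18$, and let $n$ be large. Each assignment represents exactly one hypergraph. So $\Pi$ has members on $n$ vertices, and by Lemma~\ref{lem:cells} it has at most $e^{O(n\ln n)}$ of them. Fix one, say $G_0$. Choose a random set $B$ of $\lceil4\epsilon n\rceil$ vertices, and form $G$ by deciding each $q$-set that meets $B$ with a fair coin.

There are $R\ge4\epsilon\binom nq$ such sets. A fixed hypergraph differs from $G$ on at least $R/4$ of them, except with probability $e^{-R/8}$. By a union bound, $G$ is $\epsilon$-far from $\Pi$ with probability $1-o(1)$. A tester that inspects $s$ vertices behaves identically on $G$ and $G_0$ unless its run on $G_0$ meets $B$. This has probability at most $s|B|/n$, so $s=\Omega(1/\epsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:queries}]
Draw the set $S$ of $s=\wO(q^3d^3/\epsilon)$ variables used by the tester above. Read the constraints on $m$ independent random $q$-subsets of $S$, and accept if they can be satisfied simultaneously. Satisfiable instances are always accepted.

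If $\phi$ is $\epsilon$-far, then $\opt(\phi[S])\ge\epsilon/4$ with probability at least $\frac45$. The set of constraints of $\phi[S]$ that an assignment violates is determined by the signs of at most $\kappa s^q$ polynomials in $ds$ variables. By Lemma~\ref{lem:cells}, there are $e^{O(qds\ln(\kappa s))}$ such sets. The chosen constraints miss any one of them with probability at most $e^{-\epsilon m/4}$. For $m=O(qds\ln(\kappa s)/\epsilon)$, they meet all of them with probability at least $\frac9{10}$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:real} fails over the integers. Let $\pi_1,\dots,\pi_m$ be distinct primes, and divide the variables equally among the types $(i,\beta)\in[m]\times\{0,1\}$. Each variable takes a value $(y,z)\in\mathbb Z^2$. Two variables of types $(i,\beta)$ and $(i',\beta')$ are constrained by
\[
y=y',\qquad y=\beta+\pi_iz,\qquad y'=\beta'+\pi_{i'}z'.
\]
Each integer $y$ is compatible with at most half of the types, so every assignment violates at least half of the constraints. But a random $s$-set has distinct indices $i$ with probability at least $1-s^2/m$, and it is then satisfiable by the Chinese remainder theorem. The bounds on sign vectors still hold for integer points. The step that fails is the elimination of $y$ in Lemma~\ref{lem:container}.
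\end{remark}

\section{Higher-Order Constraints and Nondeterministic Testing}\label{sec:order}

In this section we prove Theorem~\ref{thm:order} and its consequences. We first describe a procedure that turns a CSP of order $r$ into one of order $r-1$. We show that it does not decrease the optimum of the whole instance by much, and that it does not increase the optimum of a sample by much. The theorem then follows by induction on $r$.

\subsection{Fingerprint Procedure}

Let $\phi$ be a CSP of order $r\ge1$ and arity $q$ on $V$, with an ordered alphabet $\Sigma$ of size $k$. Fix positive integers $T$ and $t$, and put $w=Ttq$. Let $\cY=(Y_{\tau,i})_{\tau\in[T],\,i\in[t]}$ be a list of $(q-r)$-subsets of $V$, which we call \emph{reference sets}. Let $Z$ be their union, so that $|Z|\le w$.

We define a CSP $\phi_\cY$ of order $r-1$ and arity $q$ on $V\setminus Z$. The label of a set $a$ with $|a|\le r-1$ consists of:
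\begin{itemize}
\item an \emph{own value} in $\Sigma$; and
\item a \emph{stored value} in $\Sigma$ for each $(\tau,i)$ and each nonempty $B\subseteq Y_{\tau,i}$ with $|a|+|B|\le r$.
\end{itemize}
The stored value should be thought of as a value for $a\cup B$. These labels fit in an alphabet of size $k'=k^{1+Ttq^r}$.

The labels are decoded as follows. Let $e\subseteq V\setminus Z$ be an $r$-set and let $y\in\Sigma$. For each $(\tau,i)$, assign values to the subsets of $e\cup Y_{\tau,i}$ of size at most $r$ by three rules:
\begin{enumerate}
\item The set $e$ receives $y$.
\item Each proper subset of $e$ receives its own value.
\item Each set $a\cup B$, with $a\subseteq e$ and $\emptyset\ne B\subseteq Y_{\tau,i}$, receives the corresponding stored value in the label of $a$.
\end{enumerate}
In the third rule $|a|\le r-1$, so $a$ does have a label. Let $\hat f_\tau(e,y)$ be the average over $i\in[t]$ of the resulting costs $c_{e\cup Y_{\tau,i}}$. Let $y_\tau(e)$ be the first $y$ that minimizes $\hat f_\tau(e,y)$.

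The \emph{decoded assignment} gives each set of size less than $r$ its own value. It gives each $r$-set $e$ the value $y_\tau(e)$, for an independent uniformly random $\tau\in[T]$. The cost of a $q$-set $Q$ in $\phi_\cY$ is the expectation of $c_Q$ under the decoded assignment. Since $y_\tau(e)$ depends only on the labels of proper subsets of $e$, this cost depends only on the labels of subsets of $Q$, as required.

Every assignment of $\phi_\cY$ decodes to a random assignment of $\phi[V\setminus Z]$ with the same expected cost. At most a $qw/n$ fraction of all $q$-sets meet $Z$. Therefore, for every $\cY$ with $|V\setminus Z|\ge q$,
\begin{equation}\label{eq:sound}
\opt(\phi)\le\opt(\phi[V\setminus Z])+\frac{qw}{n}\le\opt(\phi_\cY)+\frac{qw}n.
\end{equation}

\subsection{Order Reduction Lemma}

\begin{lemma}\label{lem:reduction}
Let $N=\binom qr$ and $T\ge2N$, and let $S\subseteq V$ have size $s\ge w+q$. If the reference sets are independent random $(q-r)$-subsets of $S$, then
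\[
\E_\cY\opt\big(\phi_\cY[S\setminus Z]\big)\le\opt(\phi[S])+N\sqrt{\frac{2\ln(2k)}t}+\frac{4N^2}T+\frac{Ntrq+qw}{s}.
\]
\end{lemma}
\begin{proof}
Fix an optimal assignment $\lambda$ of $\phi[S]$. We consider random assignments of the following form. Sets of size less than $r$ take their values from $\lambda$, and each $r$-set $e$ independently takes a value from a distribution $p(e)$ on $\Sigma$. Let $F(p)$ be the expected cost of such an assignment in $\phi[S]$. Let $f_p(e,y)$ be the expected value of $c_Q$ when $e$ is set to $y$, the other values are drawn from $p$, and $Q$ is a random $q$-set with $e\subseteq Q\subseteq S$.

Start from $p_0(e)=\delta_{\lambda(e)}$, the point mass at $\lambda(e)$. In round $\tau=1,\dots,T$, draw the sets $Y_{\tau,1},\dots,Y_{\tau,t}$. Independently, draw $t$ assignments $x_{\tau,1},\dots,x_{\tau,t}$ from $p_{\tau-1}$.

Call an $r$-set $e\subseteq S$ \emph{clear} in round $\tau$ if it is disjoint from all the sets $Y_{\tau,i}$ of that round. For a clear $e$, let $\hat f_\tau(e,y)$ be the average over $i$ of the cost of $e\cup Y_{\tau,i}$ under $x_{\tau,i}$, with the value of $e$ replaced by $y$. Let $y_\tau(e)$ be the first minimizer of $\hat f_\tau(e,\cdot)$. If $e$ is not clear, let $y_\tau(e)=\lambda(e)$. Finally, set
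\[
p_\tau(e)=p_{\tau-1}(e)+\frac1T\big(\delta_{y_\tau(e)}-\delta_{\lambda(e)}\big).
\]
Each $p_\tau(e)$ is a probability distribution, and $p_T(e)$ is the distribution of $y_\tau(e)$ for a uniformly random $\tau$.

We bound the change of $F$ in one round. Condition on all earlier rounds, and write $f=f_{p_{\tau-1}}$. The expected cost of a $q$-set is multilinear in the $N$ distributions on its $r$-subsets, and each of these changes by at most $2/T$ in $\ell_1$ norm. Hence
\[
F(p_\tau)-F(p_{\tau-1})\le\frac NT\,\E_e\big[f(e,y_\tau(e))-f(e,\lambda(e))\big]+\frac{4N^2}{T^2},
\]
where $e$ is a random $r$-subset of $S$.

Fix $e$. It fails to be clear with probability at most $trq/s$, and the bracket is always at most $1$. If $e$ is clear, the bracket is at most $2\max_y|\hat f_\tau(e,y)-f(e,y)|$, because $y_\tau(e)$ minimizes $\hat f_\tau(e,\cdot)$. Conditioned on $e$ being clear, $\hat f_\tau(e,y)$ is an average of $t$ independent $[0,1]$-valued variables with mean $f(e,y)$. By Hoeffding's lemma, the expectation of the maximum is at most $\sqrt{\ln(2k)/(2t)}$. Summing over the rounds gives
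\begin{equation}\label{eq:rounds}
\E F(p_T)\le\opt(\phi[S])+N\sqrt{\frac{2\ln(2k)}t}+\frac{Ntrq}s+\frac{4N^2}T.
\end{equation}

It remains to express $p_T$ as an assignment of $\phi_\cY[S\setminus Z]$. Give each $a\subseteq S\setminus Z$ of size at most $r-1$ the own value $\lambda(a)$ and the stored values $x_{\tau,i}(a\cup B)$. Every $r$-subset of $S\setminus Z$ is clear in every round. For these sets, the functions $\hat f_\tau$ of the fingerprint procedure coincide with the ones defined here. So the decoded assignment is distributed as the restriction of $p_T$ to $S\setminus Z$. At most a $qw/s$ fraction of the $q$-subsets of $S$ meet $Z$, so its cost is at most $F(p_T)+qw/s$. The lemma now follows from \eqref{eq:rounds}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:order}}

\begin{thmorder}[Precise formulation]
For every $r\ge0$ there is a constant $D_r$ such that the following holds. Let $\phi$ be a CSP on $n$ vertices with order $r$, arity $q\ge\max(r,2)$ and alphabet size $k$. If $S$ is a random $s$-set with $(q\ln(2k)/\epsilon)^{D_r}\le s\le n$, then
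\[
\E\big|\opt(\phi[S])-\opt(\phi)\big|\le\epsilon.
\]
\end{thmorder}
\begin{proof}
Put $x=q\ln(2k)/\epsilon$, and note that $x\ge2$. We first prove by induction on $r$ that there is a constant $D'_r$ such that
\begin{equation}\label{eq:induction}
\E\opt(\phi[S])\ge\opt(\phi)-\epsilon\qquad\text{whenever }x^{D'_r}\le s\le n.
\end{equation}

If $r=0$, the only variable is that of the empty set. So $\opt(\phi[S])$ is the minimum of $k$ sample averages, each with mean at least $\opt(\phi)$. The exponential bound of Lemma~\ref{lem:fixed} gives $\E\opt(\phi[S])\ge\opt(\phi)-q\sqrt{2\ln k/s}$. Hence we may take $D'_0=3$.

Now let $r\ge1$, and put
\[
N=\binom qr,\qquad T=\lceil20N^2/\epsilon\rceil,\qquad t=\lceil50N^2\ln(2k)/\epsilon^2\rceil.
\]
The quantities $N,T,t,w$ and $\ln k'$ are all at most $x^{O(r)}$. So if $D'_r$ is large enough and $s\ge x^{D'_r}$, then
\[
\frac{Ntrq+2qw}{s}\le\frac\epsilon5\qquad\text{and}\qquad s-w\ge\Big(\frac{5q\ln(2k')}{\epsilon}\Big)^{D'_{r-1}}\ge q.
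\]

Draw $S$, and then draw $\cY$ inside $S$ as in Lemma~\ref{lem:reduction}. The joint distribution of $(S,\cY)$ is invariant under permutations of $V$. So, conditioned on $\cY$, the set $S\setminus Z$ is a random $(s-|Z|)$-subset of $V\setminus Z$. The instance $\phi_\cY$ has order $r-1$ and depends only on $\phi$ and $\cY$. By the induction hypothesis with accuracy $\epsilon/5$, and by \eqref{eq:sound},
\[
\E\big[\opt(\phi_\cY[S\setminus Z])\,\big|\,\cY\big]\ge\opt(\phi_\cY)-\frac\epsilon5\ge\opt(\phi)-\frac{qw}s-\frac\epsilon5.
\]
On the other hand, conditioning on $S$ and applying Lemma~\ref{lem:reduction} gives
\[
\E\opt(\phi_\cY[S\setminus Z])\le\E\opt(\phi[S])+\frac{2\epsilon}5+\frac{Ntrq+qw}s.
\]
Together these inequalities prove \eqref{eq:induction}.

Finally, let $W\ge\opt(\phi[S])$ be the cost on $S$ of a fixed optimal assignment of $\phi$. Then $\E W=\opt(\phi)$. Using Lemma~\ref{lem:fixed}, and \eqref{eq:induction} with accuracy $\epsilon/2$, we get
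\[
\E\big|\opt(\phi[S])-\opt(\phi)\big|\le\E\big[W-\opt(\phi[S])\big]+\E\big|W-\opt(\phi)\big|\le\frac\epsilon2+\frac{2q}{\sqrt s}.
\]
This is at most $\epsilon$ when $D_r$ is large enough.
\end{proof}

Applying the theorem with accuracy $\epsilon/3$ and using Markov's inequality, we see that $\opt(\phi[S])$ is within $\epsilon$ of $\opt(\phi)$ with probability at least $\frac23$.

\subsection{Proofs of Theorem~\ref{thm:nondet} and Corollary~\ref{cor:estimate}}

\begin{proof}[Proof of Theorem~\ref{thm:nondet}]
By letting the verifier draw extra vertices and ignore them, we may assume that $q\ge\max(r,2)$. Given an input $G$, define a CSP $\phi_G$ of order $r$ as follows. The variable of a set $e$ lists the colors of all orderings of $e$. The alphabet then has size at most $k^{r!}$, and assignments encode certificates. The cost $c_Q$ is the probability that the verifier rejects, conditioned on its vertices forming the set $Q$.

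The cost of an assignment is thus the probability that the corresponding certificate is rejected. Hence $\opt(\phi_G)\le\frac13$ if $G\in\Pi$, and $\opt(\phi_G)\ge\frac23$ if $G$ is $\epsilon$-far from $\Pi$.

The tester draws a random set $S$ and computes $\opt(\phi_G[S])$, which depends only on $G[S]$. It accepts if this value is below $\frac12$. By Theorem~\ref{thm:order} with accuracy $\frac17$, a sample of size $\mathrm{poly}(q,\log k)$ gives the correct answer with probability at least $\frac23$. If the verifier has one-sided error and $G\in\Pi$, then $\opt(\phi_G)=0$. In that case $\opt(\phi_G[S])=0$ for every $S$, so the tester always accepts.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:estimate}]
By repetition, $\Pi$ has a canonical $\epsilon$-tester with error probability at most $\epsilon$ and sample size $q'=O(q\ln(1/\epsilon)+r)$, where $q'\ge\max(r,2)$. Let $\rho(G')$ be the probability that it rejects $G'$.

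Given $G$, define a CSP $\phi$ of order $r$ and arity $q'$ with binary variables. The values on the $r$-sets describe a hypergraph $G'$, and the other values are ignored. The cost of $Q$ is the average of two numbers: the distance between $G[Q]$ and $G'[Q]$, and the probability that the tester rejects $G'$ when its sample is $Q$. Then
\[
2\opt(\phi)=\min_{G'}\big(\dist(G,G')+\rho(G')\big).
\]

Taking $G'$ to be a nearest member of $\Pi$ shows that $2\opt(\phi)\le\dist(G,\Pi)+\epsilon$. Conversely, consider any $G'$. If it is $\epsilon$-far from $\Pi$, then $\rho(G')\ge1-\epsilon\ge\dist(G,\Pi)-\epsilon$. If it is not, then $\dist(G,G')\ge\dist(G,\Pi)-\epsilon$. So $2\opt(\phi)$ is within $\epsilon$ of $\dist(G,\Pi)$. Estimating $\opt(\phi)$ to within $\epsilon$ by Theorem~\ref{thm:order} completes the proof.
\end{proof}

\end{document}
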